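\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ome}{\omega}
\newcommand{\Ome}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\ev}{ev}
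\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{$L^2$-cohomology and spectral gap of a pinned loop group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact simply connected Lie group $G$ we study square-integrable differential forms on the based loop group of $G$ with the Brownian bridge measure. We show that in every degree the Hodge Laplacian has discrete spectrum below $1$, and that its kernel is isomorphic to the real cohomology of the loop group. In degree zero this gives the Poincar\'e inequality, which settles a problem going back to Gross. The logarithmic Sobolev inequality, in contrast, fails. The proof adapts to loop groups Braverman's deformation of a complex by a function of the moment map.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

On a closed Riemannian manifold the Hodge Laplacian has discrete spectrum, and its kernel is the real cohomology. The group $\Ome G$ of continuous based loops in a compact Lie group $G$ also carries a Hodge Laplacian $\Box_p$ on $p$-forms, with the Brownian bridge measure $\nu$ in the role of the volume. Here there is no local compactness, and the curvature term in the Weitzenb\"ock formula is unbounded below. In this paper we prove that nevertheless, for simply connected $G$ and all $p\ge0$,
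\begin{equation}\label{E:main}
 \operatorname{spec}_{\rm ess}\Box_p\subset[1,\infty),
 \qquad \Ker\Box_p\ \simeq\ H^p(\Ome G;\RR).
\end{equation}
In particular, the exterior derivative has closed range, and $\nu$ satisfies the Poincar\'e inequality
\begin{equation}\label{E:Poincare}
 \int f^2\,d\nu-\Big(\int f\,d\nu\Big)^2\ \le\ C\int|\n f|^2\,d\nu .
\end{equation}

\subsection{The assumptions}
The group $G\ne\{e\}$ is compact, connected and simply connected. Its Lie algebra $\g$ carries an arbitrary invariant scalar product, so bridges of any duration are allowed. The metric on the loop group is the left-invariant metric $\int_0^1|\dot h|^2ds$. Inversion of loops converts it into the right-invariant one.

\subsection{Earlier work}
Getzler \cite{Ge} computed the Bochner formula on $\Ome G$. Gross proved a logarithmic Sobolev inequality for $\nu$ with an additional unbounded potential \cite{Gr91}, and showed that $\Ker\Box_0$ consists of the constants \cite{Gr93}. Two questions go back to these papers: whether \eqref{E:Poincare} holds, and whether the potential can be dropped. Positive results are known for other measures on loops, namely the heat kernel measure \cite{DL} and certain reweightings of the bridge measure \cite{GRW}. For the bridge measure over a Riemannian manifold, \eqref{E:Poincare} holds for hyperbolic space \cite{CLW} and fails for some compact simply connected manifolds \cite{Eb}.

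The operators $\Box_p$ and their Weitzenb\"ock formula were studied by Fang and Franchi \cite{FF1} and by Shigekawa \cite{Sh97}. For de Rham theories based on other classes of forms see \cite{JL,Ku}, and for the general problem of an $L^2$ Hodge theory on loop spaces see \cite{EL}. The closest result to \eqref{E:main} is Aida's theorem \cite{Ai} that $\Ker\Box_1=0$. To our knowledge a spectral gap was not known in any degree, and $\Ker\Box_p$ had not been computed for any $p\ge2$.

\subsection{The moment map}
Our starting point is Braverman's construction \cite{Br} of a cohomology theory for a non-compact K\"ahler manifold with a proper moment map. He conjugates the Dolbeault complex by a function of the moment map. On each isotypic component the resulting Laplacian dominates a function which tends to infinity and absorbs all the lower order terms. This gives finite dimensional cohomology with no assumption on the geometry at infinity.

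The loop group fits this picture formally. It is a K\"ahler manifold on which $S^1\times G$ acts by rotation and conjugation, and the moment map consists of the energy $E$ and of
\[
 \mu(\gamma)=\int_0^1\gamma^{-1}d\gamma\ \in\ \g ,
\]
cf.\ \cite{AP}. Since $\nu$ is formally $e^{-E}$ times the volume, the $L^2(\nu)$-complex is already a deformed complex. Our metric is not the K\"ahler one, so we use the scheme of \cite{Br} but none of its theorems. The unbounded term in the Weitzenb\"ock formula has size $|\mu|$. The estimate which absorbs it is the Hardy-type inequality
\[
 \int|\mu|\,f^2\,d\nu\ \le\ \frac{C}{\log N}\int\big(|\n f|^2+Nf^2\big)\,d\nu,
 \qquad N\ge2 .
\]

\subsection{The deformed cohomology}
To compute $\Ker\Box_p$ we use the fibration of the path group over $G$ with fiber $\Ome G$. Its local trivializations change the measure by the unbounded factors $e^{\la\xi,\mu\ra}$, so they do not preserve $L^2$. We therefore deform the complex by weights $e^{c\rho}$, where $\rho\ge|\mu|$. We show that for small $c$ the deformed cohomology does not depend on $c$. Then we compare different fibers by interlacing the weights, as is done for Hermitian metrics in \cite[\S7]{Br}.

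\subsection{The organization of the paper}
Section~\ref{S:prelim} fixes the notation, and Section~\ref{S:path} recalls the Hodge theory of the path group. The Hardy-type inequality is proved in Section~\ref{S:hardy}. In Section~\ref{S:deformed} we state the three main theorems and show that the logarithmic Sobolev inequality fails. The theorems are proved in Sections~\ref{S:prfinite}--\ref{S:prhodge}. The appendix contains the Weitzenb\"ock estimate.

\section{Preliminaries and notations}\label{S:prelim}

Constants $C$ may depend on $G$, on the scalar product and on the degree of the forms. They do not depend on the endpoint $a$ introduced below.

\subsection{Paths and loops}
Let $P$ be the group of continuous paths $\gamma:[0,1]\to G$ with $\gamma(0)=e$, and let $\PP$ be the Wiener measure on $P$. Set $\ev(\gamma)=\gamma(1)$ and $\Ome_a=\ev^{-1}(a)$. Let $\nu_a$ be the Brownian bridge measure on $\Ome_a$. Then $\PP=\int_G\nu_a\,\kappa(a)\,da$, where $\kappa$ is the heat kernel at time $1$. We have $\Ome G=\Ome_e$ and $\nu=\nu_e$.

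Let $H$ be the Hilbert space of paths $h:[0,1]\to\g$ with $h(0)=0$ and $|h|^2:=\int|\dot h|^2ds<\infty$. Let $H_0=\{h\in H:h(1)=0\}$. Identifying $\xi\in\g$ with the path $s\xi$, we get an orthogonal decomposition $H=\g\oplus H_0$.

Below $(M,H_M)$ stands for either $(P,H)$ or $(\Ome_a,H_0)$. We fix an orthonormal basis $e_i$ of $H_M$ consisting of smooth paths. The $L^2$-norm and the $L^2$-product on $M$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$.

A function is {\em cylindrical} if it is a smooth function of finitely many values $\gamma(t_j)$. For such $f$ and $h\in H_M$ put
\[
 \la\n f,h\ra=X_hf(\gamma)=\tfrac{d}{dt}\big|_{t=0}f(\gamma e^{th}).
\]
Let $\calS$ be the algebra of limits of cylindrical functions $f_n$ such that both $f_n$ and $\n f_n$ converge in every $L^q$, $q<\infty$. By \eqref{E:ibp} below, $\n$ is well defined on $\calS$.

\subsection{The anti-development}
Under $\PP$ the Stratonovich integrals
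\[
 b(t)=\int_0^t\gamma^{-1}\circ d\gamma,\qquad
 w(t)=\int_0^t\circ\,d\gamma\,\gamma^{-1}
\]
are Brownian motions in $\g$. They are also defined under $\nu_a$. Indeed, on $[0,\frac12]$ the measure $\nu_a$ has a bounded density with respect to $\PP$, and the other half of the interval is handled by the time reversal $\gamma\mapsto a^{-1}\gamma(1-\cdot)$. For the same reason $\sup|b|$ and $\sup|w|$ have exponential moments of all orders on $M$. Set
\[
 \mu=b(1),\qquad \beta(h)=\int_0^1\la\dot h,db\ra\quad\text{for smooth }h\in H .
\]

We use the quasi-invariance theorem of Malliavin and Malliavin \cite{MM}. For a smooth path $k\in P$ and $a'=ak(1)$ it reads
\begin{equation}\label{E:quasi}
 \kappa(a')\int F\,d\nu_{a'}=\kappa(a)\int F(\gamma k)\,
 e^{-\int\la\dot kk^{-1},db\ra-\frac12\int|\dot kk^{-1}|^2ds}\,d\nu_a .
\end{equation}
Differentiating in $k$ we get, for smooth $h\in H_M$,
\begin{equation}\label{E:ibp}
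 \int_MX_hf=\int_M\beta(h)\,f .
\end{equation}

Let $\ell:G\to\g$ be a smooth equivariant map which inverts $\exp$ near $e$. Then $b$ and $w$ are limits of sums of the increments $\ell(\gamma(t_i)^{-1}\gamma(t_{i+1}))$ and $\ell(\gamma(t_{i+1})\gamma(t_i)^{-1})$. Differentiation of these sums gives the standard facts (cf.\ \cite{Gr91,Gr93}) that the components of $b(t)$ and $w(t)$ lie in $\calS$, and that
\begin{equation}\label{E:Xb}
 X_hb(t)=h(t)+[b(t),h(t)]-\int_0^t[b,\dot h]\,ds,\qquad
 X_hw(t)=\int_0^t\Ad_\gamma\dot h\,ds .
\end{equation}
Define a skew-adjoint operator $A_h$ on $H$ by $(A_hk)(t)=\int_0^t[h,\dot k]\,ds$. For smooth $h$ and $k$, \eqref{E:Xb} gives
\begin{equation}\label{E:Xbeta}
 X_k\beta(h)=\la k,h\ra+\beta(A_kh).
\end{equation}

\subsection{Differential forms}
A $p$-form on $M$ is a function with values in the Hilbert space $\Lambda^pH_M$, in which the monomials $e_{i_1}\wedge\dots\wedge e_{i_p}$, $i_1<\dots<i_p$, are orthonormal. It is {\em cylindrical} if it is a smooth function of finitely many $\gamma(t_j)$. It is {\em elementary} if, in addition, it involves only finitely many monomials.

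Let $\Gamma_h$ be the compression of $A_h$ to $H_M$, extended to $\Lambda^pH_M$ as a derivation. Since $A_hk-A_kh=[h,k]$, the Levi-Civita connection is $\n_h=X_h+\Gamma_h$. We write $\n_i$ and $\Gamma_i$ when $h=e_i$. From $\sum_i|e_i(s)|^2\le\dim\g$ we get
\begin{equation}\label{E:Gamma}
 \sum_i|\Gamma_iv|^2\le C|v|^2,\qquad v\in\Lambda^pH_M .
\end{equation}
Let $\W^p=\W^p(M)$ be the completion of the cylindrical, or equivalently the elementary, $p$-forms in the norm $\|\ome\|_1^2=\|\ome\|^2+\|\n\ome\|^2$.

The operator $d=\sum_ie_i\wedge\n_i$ preserves cylindrical forms. On paths of finite energy it is the usual exterior derivative, so $d^2=0$. By \eqref{E:ibp} it is closable. We denote its closure by $d$ and the adjoint by $d^*$. The Hodge Laplacian $\Box_p=dd^*+d^*d$ is the self-adjoint operator on $p$-forms with form domain $\Dom d\cap\Dom d^*$.

A bounded function in $\calS$ with bounded gradient is called a {\em multiplier}. Multipliers preserve $\W^p$, $\Dom d$ and $\Dom d^*$, and the Leibniz rule holds.

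\subsection{An exhaustion function}
Set $\bar b(s)=b(s)-s\mu$ and
\[
 Q=\int_0^1|\bar b(s)|^2ds,\qquad \rho=\big(1+|\mu|^2+Q\big)^{1/2}.
\]
By \eqref{E:Xb}, both $|X_h\mu|$ and the $L^2[0,1]$-norm of $X_h\bar b$ are at most $C\rho|h|$. If $h\in H_0$, then $X_h\mu=-\int[\bar b,\dot h]\,ds-[\mu,\int s\dot h\,ds]$, and the last term is orthogonal to $\mu$. Hence
\begin{equation}\label{E:gradrho}
 |\n\mu|+|\n\rho|\le C\rho\ \ \text{on }M,\qquad
 |\n\rho|^2\le CQ\ \ \text{on }\Ome_a .
\end{equation}
Fix a smooth $\theta:\RR\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Then $\theta_R=\theta(\rho/R)$ is a multiplier, and
\begin{equation}\label{E:cutoff}
 |\n\theta_R|\le C\,1_{\{\rho\ge R\}}
\end{equation}
with $C$ independent of $R$. We say that a form has {\em bounded support} if it vanishes outside some set $\{\rho\le R\}$.

\subsection{The tubular neighborhood}
Let $B_\eps\subset\g$ be the ball of small radius $\eps$ centered at $0$. Following Gross \cite{Gr91}, we identify $B_\eps\times\Ome_a$ with a neighborhood of $\Ome_a$ in $P$ by
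\[
 \Psi_a(\xi,\sigma)=i_\xi(\sigma),\qquad i_\xi(\sigma)(s)=\sigma(s)e^{s\xi}.
\]
Let $\pi_a(\xi,\sigma)=\sigma$. In the left-invariant frames the differential of $\Psi_a$ is an invertible operator $J_\xi$ on $H=\g\oplus H_0$. It does not depend on $\sigma$, it is smooth in $\xi$, and $J_0=1$. Thus $i_\xi^*$ preserves cylindrical forms, and so does $\pi_a^*$ after a cut-off in $\xi$. Both maps commute with $d$.

Let $j$ be the Jacobian of $\exp$. By \eqref{E:quasi},
\begin{equation}\label{E:tube}
 \Psi_a^*\PP=\kappa(a)\,m\,d\xi\,d\nu_a,\qquad
 m(\xi,\sigma)=j(\xi)\,e^{-\la\xi,\mu(\sigma)\ra-|\xi|^2/2}.
\end{equation}
Also $b(t)\circ i_\xi=t\xi+\Ad_{e^{-t\xi}}b(t)+\int_0^t\ad_\xi\Ad_{e^{-s\xi}}b(s)\,ds$. Therefore
\begin{equation}\label{E:loss}
 |\log m|+|\rho\circ i_\xi-\rho|\ \le\ C|\xi|\,\rho\qquad\text{on }\Ome_a .
\end{equation}

\section{Hodge theory on the path group}\label{S:path}

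In this section we recall what we need about the flat space $P$.

\subsection{The Wiener space}
Define an orthogonal operator $U$ on $H$ by $(Uh)(t)=\int_0^t\Ad_\gamma\dot h\,ds$. Then $X_hw=Uh$ and $X_h(Uk)=UA_hk$. Hence the pair $(w,U)$ identifies $P$ with the classical Wiener space, and $\n$ with the Malliavin derivative, cf.\ \cite{FF2,Sh97}. Since $w(t)\in\calS$ and $U^{-1}k\in\W^1(P)$ for $k\in H$, it identifies $\W^p(P)$ with the usual Sobolev space.

By a theorem of Shigekawa \cite{Sh86}, on $p$-forms on $P$ we have
\begin{equation}\label{E:Shigekawa}
 \Dom d\cap\Dom d^*=\W^p(P),\qquad \Box_p=\n^*\n+p .
\end{equation}
The spectrum of $\n^*\n$ consists of the non-negative integers, and its kernel on functions is $\RR$. So the $L^2$-cohomology of $P$ is $\RR$, in degree $0$.

By the Gaussian logarithmic Sobolev inequality \cite{Gr75}, the functions $|\alpha|^2$ are uniformly integrable when $\alpha$ runs over a bounded subset of $\W^p(P)$.

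\subsection{Partial homotopies}\label{SS:homotopy}
Split off the first $N$ Gaussian coordinates, so that $P=\RR^N\times P'$. Let $K_N$ be the operator $d^*\Box^{-1}$ of the factor $P'$, set equal to zero on the constants of $P'$. Let $\Pi_N$ be the orthogonal projection onto the forms on $\RR^N$. Then
\begin{equation}\label{E:KN}
 dK_N+K_Nd=1-\Pi_N,\qquad \|K_N\alpha\|^2+\|K_N^*\alpha\|^2\le\|\alpha\|^2 ,
\end{equation}
and $K_N$ commutes with multiplication by bounded functions on $\RR^N$.

If $\alpha_j$ and $d\alpha_j$ tend weakly to $0$, while $\alpha_j'$ and $d^*\alpha_j'$ are bounded, then
\begin{equation}\label{E:PiN}
 (\Pi_N\alpha_j,\alpha'_j)\to0 .
\end{equation}
Indeed, on $\RR^N$ we have $1=\Pi_0+dK+Kd$ with $\Pi_0$ and $K$ compact. Apply this identity to $\Pi_N\alpha_j$ and pair with $\alpha_j'$.

\section{The Hardy-type inequality}\label{S:hardy}

In this section $M=\Ome_a$. We show that the moment map is an infinitesimally small perturbation of the Dirichlet form. Then we compare the Sobolev norm with the graph norm of $d+d^*$.

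\begin{Prop}\label{P:hardy}
For all $f\in\W^0$ and all integers $N\ge2$,
\begin{align}
 \int Q\,f^2&\le C\|f\|_1^2,\label{E:hardyQ}\\
 \int|\mu|\,f^2&\le\frac{C}{\log N}\big(\|\n f\|^2+N\|f\|^2\big).\label{E:hardymu}
\end{align}
\end{Prop}

\begin{proof}
It is enough to consider $f\in\calS$. Let $h\in H_0$ be smooth. By \eqref{E:ibp},
\[
 \int\beta(h)X_h(f^2)=\int\big(\beta(h)^2-X_h\beta(h)\big)f^2 .
\]
Expanding $\int(X_hf-\frac12\beta(h)f)^2\ge0$ and using \eqref{E:Xbeta}, we obtain
\begin{equation}\label{E:onefield}
 \|X_hf\|^2\ \ge\ \int\Big(\tfrac14\beta(h)^2-\tfrac12|h|^2-\tfrac12\beta(A_hh)\Big)f^2 .
\end{equation}
If $h$ takes values in a line of $\g$, then $A_hh=0$, and so
\begin{equation}\label{E:line}
 \int\beta(h)^2f^2\le4|h|^2\,\|f\|_1^2 .
\end{equation}
Expanding $\bar b$ in a sine series gives $Q=\sum_{j,\zeta}(\pi j)^{-2}\beta(h_{j\zeta})^2$. Here $j\ge1$, $\zeta$ runs over an orthonormal basis of $\g$, and $\dot h_{j\zeta}=\sqrt2\cos(\pi js)\zeta$. Thus \eqref{E:line} implies \eqref{E:hardyQ}.

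Now let $u,v\in\g$ be unit vectors. Define orthonormal vectors $h_k\in H_0$ by
\[
 \dot h_k=u\cos2\pi ks+v\sin2\pi ks,\qquad k\ge1 .
\]
Then $[h_k,\dot h_k]=\frac1{2\pi k}(1-\cos2\pi ks)\,[u,v]$. Hence
\[
 2\pi\sum_{k\le N}\beta(A_{h_k}h_k)=\Big(\sum_{k\le N}\frac1k\Big)\la[u,v],\mu\ra-\beta(g_N),
 \qquad \dot g_N=\sum_{k\le N}\frac{\cos2\pi ks}{k}\,[u,v].
\]
The path $g_N\in H_0$ takes values in a line, and $|g_N|\le C$. Sum \eqref{E:onefield} over $h_1,\dots,h_N$, drop the terms $\beta(h_k)^2$, and estimate $\beta(g_N)$ by \eqref{E:line}. For $\zeta=[v,u]$ this gives
\begin{equation}\label{E:linear}
 \int\la\zeta,\mu\ra f^2\le\frac{C_\zeta}{\log N}\big(\|\n f\|^2+N\|f\|^2\big).
\end{equation}
Since $\g$ is semisimple, every $\zeta\in\g$ is a positive combination of such commutators. So \eqref{E:linear} holds for all $\zeta$.

Choose finitely many smooth functions $\chi_i$ on $\g$, homogeneous of degree $0$ outside the unit ball, and vectors $\zeta_i\in\g$, such that $\sum\chi_i^2=1$ and $|x|\le\la\zeta_i,x\ra+C$ on the support of $\chi_i$. By \eqref{E:gradrho},
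\[
 |\n\chi_i(\mu)|^2\le C\rho^2/(1+|\mu|^2)\le C(1+Q).
\]
So \eqref{E:hardyQ} gives $\|\n(\chi_i(\mu)f)\|\le C\|f\|_1$. Applying \eqref{E:linear} to $\zeta_i$ and $\chi_i(\mu)f$, and summing over $i$, we get \eqref{E:hardymu}.
\end{proof}

Apply the proposition to the components of a form $\ome\in\W^p$ and use \eqref{E:Gamma} and \eqref{E:gradrho}. For every $\delta>0$ we obtain
\begin{equation}\label{E:hardyforms}
 \int\big(\rho+|\n\rho|^2\big)|\ome|^2\le C\|\ome\|_1^2,\qquad
 \int|\mu|\,|\ome|^2\le\delta\|\n\ome\|^2+C_\delta\|\ome\|^2 .
\end{equation}

\begin{Lem}\label{L:weitz}
Every elementary $p$-form $\ome$ on $\Ome_a$ satisfies
\[
 \Big|\,\|d\ome\|^2+\|d^*\ome\|^2-\|\n\ome\|^2\Big|\le C\int(1+|\mu|)\,|\ome|^2 .
\]
\end{Lem}

This is a consequence of the Weitzenb\"ock formula, cf.\ \cite{Ge,FF1,Sh97}. A proof is given in Appendix~\ref{S:weitz}. Together with \eqref{E:hardyforms} it yields

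\begin{Cor}\label{C:gaffney}
We have $\W^p\subset\Dom d\cap\Dom d^*$, and for $\ome\in\W^p$
\begin{equation}\label{E:gaffney}
 C^{-1}\|\ome\|_1\le\|d\ome\|+\|d^*\ome\|+\|\ome\|\le C\|\ome\|_1 .
\end{equation}
\end{Cor}

\section{The deformed cohomology of a pinned loop group}\label{S:deformed}

\subsection{The deformed differential}
Suppose that $\theta_R\ome\in\Dom d$ for all $R$. Then we define $d\ome$ to be $d(\theta_{2R}\ome)$ on the set $\{\rho\le R\}$. For $c\in\RR$ let $\calC_c(M)$ be the complex of such forms for which
\[
 \|e^{c\rho}\ome\|+\|e^{c\rho}d\ome\|<\infty .
\]
By \eqref{E:cutoff}, the forms with bounded support are dense in $\calC_c(M)$ for this norm. Since $\theta_R\in\calS$ and $e^{c\rho}$ lies in every $L^q$, the cylindrical forms are dense too. In particular $\calC_0(M)=\Dom d$.

The {\em deformed cohomology} $H^p(\Ome_a,c)$ is the cohomology of $\calC_c(\Ome_a)$. We do not take the closure of the space of exact forms. Multiplication by $e^{c\rho}$ turns the differential of this complex into the closed operator
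\[
 d_c=e^{c\rho}\circ d\circ e^{-c\rho}=d-c\,d\rho\wedge
\]
on $L^2$. Let $\Box_{p,c}=d_cd_c^*+d_c^*d_c$, acting on $p$-forms on $\Ome_a$.

\begin{Thm}\label{T:finite}
For every $n$ there exists $c_0\in(0,1)$ such that the following holds for all $a\in G$, $p\le n$ and $|c|\le c_0$.
\begin{enumerate}
\item The form domain of $\Box_{p,c}$ is $\W^p$, with an equivalent norm.
\item The essential spectrum of $\Box_p$ is contained in $[1,\infty)$.
\item The essential spectrum of $\Box_{p,c}$ does not contain $0$.
\end{enumerate}
\end{Thm}
\noindent The proof is given in Section~\ref{S:prfinite}.

By (3), the Green operator $\mathcal G_c$ of $\Box_{p,c}$ is bounded, and the projection $\mathcal P_c$ onto the kernel has finite rank. Put $K=e^{-c\rho}d_c^*\mathcal G_ce^{c\rho}$ and $\Pi=e^{-c\rho}\mathcal P_ce^{c\rho}$. On $\calC_c(\Ome_a)$, in degrees less than $n$, we get
\begin{equation}\label{E:homotopy}
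 dK+Kd=1-\Pi,\qquad d\,\Pi=\Pi d=0 .
\end{equation}
So $H^p(\Ome_a,c)$ is isomorphic to the finite dimensional range $\calH^p_c$ of $\Pi$.

\begin{Thm}\label{T:indep}
For $p<n$ and $-c_0\le c\le c'\le c_0$, the inclusion of complexes induces an isomorphism $H^p(\Ome_a,c')\to H^p(\Ome_a,c)$.
\end{Thm}
\noindent The proof is given in Section~\ref{S:prindep}.

\subsection{The transgressed forms}
Let $F_1,\dots,F_r$ be homogeneous generators of the algebra of invariant polynomials on $\g$. Write $\deg F_i=m_i+1$, so that $m_i\ge1$ are the exponents of $G$. The corresponding Chern--Simons forms $\eta_i$ are bi-invariant forms on $G$ of degree $2m_i+1$, and $H^\bullet(G;\RR)=\Lambda[\eta_1,\dots,\eta_r]$.

Pull $\eta_i$ back under the map $(s,\gamma)\mapsto\gamma(s)$. Its component along $ds$ involves the velocity of $\gamma$, which Brownian paths do not have, so we use the following left-invariant substitute. Let $\vartheta(s)$ be the $\g$-valued $1$-form $h\mapsto h(s)$ on $P$. View $\vartheta$ as a connection form on $[0,1]\times P$. Its curvature is $ds\wedge\dot\vartheta$, on which $F_i$ vanishes. So its Chern--Simons form is closed. This form equals $\eta_i(s)+ds\wedge y_i(s)$, where $\eta_i(s)$ is the pull-back of $\eta_i$ under $\gamma\mapsto\gamma(s)$. Hence
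\begin{equation}\label{E:y}
 dy_i=\ev^*\eta_i,\qquad
 y_i:=\int_0^1y_i(s)\,ds=\mathrm{const}\int_0^1F_i\big(\dot\vartheta,\vartheta,[\vartheta,\vartheta]^{m_i-1}\big)\,ds .
\end{equation}
As a multilinear form in $\dot h_1,\dots,\dot h_{2m_i}$, the form $y_i$ has a bounded kernel. It is therefore a constant, and so cylindrical, form with values in $\Lambda^{2m_i}H$. Its restriction to $\Ome_a$ is closed. On the group of smooth loops these left-invariant forms freely generate the real cohomology \cite[\S4.11]{PS}:
\[
 H^\bullet(\Ome G;\RR)=\RR[y_1,\dots,y_r].
\]

\begin{Thm}\label{T:hodge}
For every $a\in G$, restriction of forms to $\Ome_a$ induces an isomorphism $\RR[y_1,\dots,y_r]\to H^\bullet(\Ome_a,0)$. Thus $\Ker\Box_p\simeq H^p(\Ome G;\RR)$ for all $p$, and
\[
 \sum_pt^p\dim\Ker\Box_p=\prod_{i=1}^r(1-t^{2m_i})^{-1}.
\]
\end{Thm}
\noindent The proof is given in Section~\ref{S:prhodge}. Taking $p=0$ in Theorems~\ref{T:finite} and~\ref{T:hodge} we obtain

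\begin{Cor}
Each measure $\nu_a$ satisfies a Poincar\'e inequality.
\end{Cor}

We finish this section by showing that the potential in the inequality of \cite{Gr91} cannot be replaced by a constant.

\begin{Prop}\label{P:LSI}
There are no constants $C_1,C_2>0$ such that $\int f^2\log f^2\,d\nu\le C_1\|\n f\|^2+C_2$ for all $f\in\W^0(\Ome G)$ with $\|f\|=1$.
\end{Prop}

\begin{proof}
Fix $\xi\ne0$ with $e^\xi=e$, and fix $\delta>0$. The measure $\nu$ charges every uniform neighborhood of the constant loop. So there is a multiplier $g$ with $\|g\|=1$ which is supported where $\int_0^1|\Ad_\sigma^{-1}\xi-\xi|^2ds\le\delta^2$. For a positive integer $N$ let $k(s)=e^{sN\xi}$, and define $f\in\calS$ by
\[
 f(k\sigma)=g(\sigma)\,e^{\phi(\sigma)/2},\qquad
 \phi=N\la\xi,w(1)\ra+N^2|\xi|^2/2 .
\]
Inversion of loops preserves $\nu$ and turns $b$ into $-w$. Hence \eqref{E:quasi} gives $\int F\,d\nu=\int F(k\sigma)e^{-\phi(\sigma)}d\nu$. It follows that $\|f\|=1$ and
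\[
 \int f^2\log f^2\,d\nu=\int g^2(\log g^2+\phi)\,d\nu=N^2|\xi|^2/2+O(N).
\]
Left translations commute with $X_h$. By \eqref{E:Xb}, $X_h\phi=N\int\la\Ad_\sigma^{-1}\xi-\xi,\dot h\ra\,ds$ for $h\in H_0$. Thus $\|\n f\|\le\|\n g\|+N\delta/2$. If $C_1\delta^2<|\xi|^2$, the inequality fails for large $N$.
\end{proof}

\section{Proof of Theorem~\ref{T:finite}}\label{S:prfinite}

By \eqref{E:hardyforms}, a form of bounded energy is concentrated where $\rho$ is bounded. There a thin tube around $\Ome_a$ is almost a product, and we can use Section~\ref{S:path}.

\subsection{Two extensions to the tube}
Let $\ome$ be a form on $\Ome_a$ with bounded support. Let $J_\xi$ act on $\Lambda^pH$ by its exterior power, and define two forms on the tube by
\[
 I\ome=\pi_a^*\ome=(J_\xi^*)^{-1}\ome(\sigma),\qquad I'\ome=m^{-1}J_\xi\,\ome(\sigma).
\]
By \eqref{E:loss}, $m$ and $m^{-1}$ are bounded where $\rho(\sigma)$ is bounded. Let $\chi\in C_c^\infty(B_\eps)$. Approximate $\ome$ by forms $\theta_R\ome_n$ with $\ome_n$ cylindrical. This shows that, on forms with a fixed bounded support, $\chi I$ maps $\W^p$ boundedly to $\W^p(P)$ and maps $\Dom d$ to $\Dom d$. Moreover,
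\begin{equation}\label{E:dI}
 d(\chi I\ome)=\chi I\,d\ome+d\chi\wedge I\ome .
\end{equation}

Let $\psi$ be a bounded measurable function on $B_\eps$, and let $\alpha$ be a form on $P$. By \eqref{E:tube},
\begin{equation}\label{E:pairing}
 (\alpha,\psi I'\ome)=\kappa(a)\int\psi(\xi)\,(i_\xi^*\alpha,\ome)\,d\xi .
\end{equation}
Apply this to $d\alpha$ with $\alpha$ cylindrical. It follows that if $\ome\in\Dom d^*$, then $\psi I'\ome\in\Dom d^*$ and
\begin{equation}\label{E:dI'}
 d^*(\psi I'\ome)=\psi I'd^*\ome .
\end{equation}

\begin{Lem}\label{L:regular}
If a $p$-form $\ome\in\Dom d\cap\Dom d^*$ on $\Ome_a$ has bounded support, then $\ome\in\W^p$.
\end{Lem}

\begin{proof}
Suppose that $\ome$ vanishes outside $\{\rho\le R\}$. Take $0\ne\chi\in C_c^\infty(B_\eps)$, and take $\chi_1\in C_c^\infty(B_{2\eps})$ with values in $[0,1]$ and equal to $1$ on $B_\eps$. Put
\[
 \alpha=\chi I\ome,\qquad Z=\chi_1(\xi)\,\theta_R(\sigma)\,\big(m^{-1}J_\xi J_\xi^*-1\big).
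\]
Then $\alpha\in\Dom d$ and $(1+Z)\alpha=\chi I'\ome\in\Dom d^*$. Choose $\eps$ so small that $|Z|\le\frac12$ pointwise. For all $\alpha'\in\W^p(P)$ we then have $\|\n(Z\alpha')\|\le\frac12\|\n\alpha'\|+L\|\alpha'\|$, with some constant $L>0$.

Let $S$ be the orthogonal projection onto the exact $p$-forms on $P$. By \eqref{E:Shigekawa} it commutes with $\n^*\n$. Hence $SZ$ has norm at most $\frac12$ on $L^2$, and at most $\frac34$ on $\W^p(P)$ with the norm $\|\n\alpha'\|+4L\|\alpha'\|$. So $1+SZ$ is invertible on both spaces. Now
\[
 (1+SZ)\alpha=(1-S)\alpha+S(1+Z)\alpha ,
\]
and both terms on the right lie in $\Dom d\cap\Dom d^*=\W^p(P)$. Therefore $\alpha\in\W^p(P)$.

Choose cylindrical $\alpha_n$ with $\sum\|\alpha_n-\alpha\|_1<\infty$. By Fubini's theorem, for almost every $\xi$ the forms $\theta_R\,i_\xi^*\alpha_n$ converge in $\W^p(\Ome_a)$. Their limit is $\chi(\xi)\ome$.
\end{proof}

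The next lemma replaces the Rellich theorem. Its proof is a version of the div-curl argument of Murat and Tartar \cite{Mu}.

\begin{Lem}\label{L:compact}
If $\ome_j\to0$ weakly in $\W^p(\Ome_a)$, then
\[
 \limsup\|\ome_j\|^2\le\limsup\big(\|d\ome_j\|^2+\|d^*\ome_j\|^2\big).
\]
\end{Lem}

\begin{proof}
By \eqref{E:hardyforms}, $\|1_{\{\rho\ge R\}}\ome_j\|=O(R^{-1/2})$ uniformly in $j$. In view of \eqref{E:cutoff}, it suffices to prove the lemma for $\theta_R\ome_j$. So we assume that the $\ome_j$ have a common bounded support.

Fix $\delta>0$. Let $v=\kappa(a)\vol(B_\eps)$ and $\psi=v^{-1/2}1_{B_\eps}$. Let $\chi$ be a smooth function with values in $[0,v^{-1/2}]$, equal to $\psi$ on $B_\eps$ and supported in a slightly larger ball. As $\eps\to0$ we have $J_\xi\to1$, and $m\to1$ uniformly on the common support. So we can choose $\eps$ and $\chi$ such that, on forms of degree at most $p+1$ with this support,
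\[
 \|\chi I\|\le1+\delta,\qquad\|\psi I'\|\le1+\delta,\qquad\|\chi I-\psi I'\|\le\delta
\]
in the $L^2$ operator norm.

Put $\alpha_j=\chi I\ome_j$, $\alpha_j'=\psi I'\ome_j$ and $u_j=d\chi\wedge I\ome_j$. By \eqref{E:pairing}, $(\alpha_j,\alpha_j')=\|\ome_j\|^2$. Hence \eqref{E:KN}, \eqref{E:dI} and \eqref{E:dI'} give
\begin{multline}\label{E:four}
 \|\ome_j\|^2=(K_N\alpha_j,\psi I'd^*\ome_j)+(\chi I\,d\ome_j,K_N^*\alpha_j')\\
 +(\Pi_N\alpha_j,\alpha_j')+(K_Nu_j,\alpha_j').
\end{multline}
By \eqref{E:KN}, $\|K_N\alpha_j\|^2+\|K_N^*\alpha_j'\|^2\le(1+2\delta)^2\|\ome_j\|^2$. So the first two terms together are at most
\[
 (1+2\delta)^2\,\|\ome_j\|\,\big(\|d\ome_j\|^2+\|d^*\ome_j\|^2\big)^{1/2}.
\]
For fixed $N$ the third term tends to $0$ by \eqref{E:PiN}.

Let $T=\Psi_a(B_\eps\times\Ome_a)$. Then $u_j$ vanishes on $T$, and $\alpha_j'$ vanishes outside $T$. Choose sets $T_N$ which depend only on the first $N$ Gaussian coordinates and satisfy $\PP(T\triangle T_N)\to0$. Since $K_N$ commutes with $1_{T_N}$,
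\[
 |(K_Nu_j,\alpha_j')|\le\|1_{T_N\setminus T}\,u_j\|\,\|\alpha_j'\|+\|u_j\|\,\|1_{T\setminus T_N}\,\alpha_j'\| .
\]
Both $|u_j|$ and $|\alpha_j'|$ are dominated by $|\chi_1I\ome_j|$ for a suitable smooth function $\chi_1(\xi)$ with compact support. The forms $\chi_1I\ome_j$ are bounded in $\W^p(P)$, so their squares are uniformly integrable. Hence the fourth term of \eqref{E:four} tends to $0$ as $N\to\infty$, uniformly in $j$. Now let $j\to\infty$, then $N\to\infty$, and finally $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:finite}}
By \eqref{E:hardyforms}, the operators $d_c-d$ and $d_c^*-d^*$ map $\W^p$ to $L^2$ with norm at most $C|c|$. So for small $c_0$, \eqref{E:gaffney} holds with $d_c$ in place of $d$. Let $\ome\in\Dom d_c\cap\Dom d_c^*$. Then $\theta_R\ome\in\Dom d\cap\Dom d^*$, and so $\theta_R\ome\in\W^p$ by Lemma~\ref{L:regular}. By \eqref{E:cutoff}, $\theta_R\ome\to\ome$ in the graph norm of $d_c+d_c^*$. This proves (1).

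Let $\lambda$ be in the essential spectrum of $\Box_{p,c}$. Then there are forms $\ome_j$ of norm $1$ which tend weakly to $0$ and satisfy $\|d_c\ome_j\|^2+\|d_c^*\ome_j\|^2\to\lambda$. By (1) they tend weakly to $0$ in $\W^p$. If $c=0$, Lemma~\ref{L:compact} gives $\lambda\ge1$, which is (2). If $\lambda=0$, then $\limsup\|\ome_j\|_1\le C$, and the lemma gives $1\le C|c|$. This is impossible for small $c_0$, which proves (3). \hfill$\square$

\section{Proof of Theorem~\ref{T:indep}}\label{S:prindep}

Fix $a$ and $c\in[-c_0,c_0]$. We use the method of Combes and Thomas \cite{CT}.

\begin{Lem}\label{L:CT}
For all sufficiently small $|\tau|$, the operators $K$ and $\Pi$ of \eqref{E:homotopy} are bounded for the norm $\|e^{(c+\tau)\rho}\,\cdot\,\|$ in degrees at most $n$.
\end{Lem}

\begin{proof}
Let $\rho_R=R\arctan(\rho/R)$ and $u=e^{\tau\rho_R}$. Then $u^{\pm1}$ are multipliers, $|\n\rho_R|\le|\n\rho|$, and $\rho_R$ increases to $\rho$ as $R\to\infty$. Let $q$ be the bilinear form of $\Box_{p,c}$. By \eqref{E:hardyforms}, for $|\tau|\le1$ and uniformly in $R$,
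\[
 |q(u^{-1}\ome,u\ome')-q(\ome,\ome')|\le C|\tau|\,\|\ome\|_1\|\ome'\|_1 .
\]

Take a circle around $0$ which separates $0$ from the rest of the spectrum of $\Box_{p,c}$. For $z$ on this circle, $q-z$ defines an isomorphism of the complexification of $\W^p$ onto its dual, with uniformly bounded inverse. Hence for small $|\tau|$ the operators
\[
 u\,(\Box_{p,c}-z)^{-1}u^{-1}:L^2\to\W^p
\]
are bounded uniformly in $z$ and $R$. Integrating against $dz$ and $dz/z$, we get the same for $u\mathcal P_cu^{-1}$ and $u\mathcal G_cu^{-1}$. By \eqref{E:hardyforms}, the operators $ud_c^*u^{-1}:\W^p\to L^2$ are also uniformly bounded. It remains to let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:indep}}
Cylindrical forms are dense in every $\calC_{c+\tau}(\Ome_a)$. So by Lemma~\ref{L:CT}, for small $|\tau|$ the space $\calH_c^p$ lies in $\calC_{c+\tau}(\Ome_a)$, and the identities \eqref{E:homotopy} and $\Pi^2=\Pi$ extend to this complex. Hence $\calH^p_c$ maps isomorphically onto $H^p(\Ome_a,c+\tau)$ for $p<n$. This proves the theorem for any two weights close to $c$. The interval $[-c_0,c_0]$ is compact, so the general case follows. \hfill$\square$

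\section{Proof of Theorem~\ref{T:hodge}}\label{S:prhodge}

\subsection{The plan of the proof}
We push forward to $G$ the forms on $P$ which decay at some exponential rate. The cohomology sheaves of the resulting complex are locally constant, with stalks $H^p(\Ome_a,0)$. Its global cohomology is trivial. As in Borel's transgression theorem, these two facts determine the stalks.

Throughout the section we fix $n$, and we take $c_0$ from Theorem~\ref{T:finite}. For $p<n$ we identify all the spaces $H^p(\Ome_a,c)$, $|c|\le c_0$, by Theorem~\ref{T:indep}.

\subsection{The sheaves $\calA_c$}
For an open set $V\subset G$, let $\calA_c(V)$ consist of the forms $\alpha$ on $\ev^{-1}(V)$ such that
\[
 (\chi\circ\ev)\,\alpha\ \in\ \bigcup_{c'>c}\calC_{c'}(P)\qquad\text{for all }\chi\in C_c^\infty(V).
\]
Then $\calA_c$ is a complex of fine sheaves, and
\begin{equation}\label{E:sandwich}
 \calA_0(G)\subset\calC_0(P)\subset\calA_{-c_0}(G).
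\end{equation}

\begin{Lem}\label{L:stalk}
Let $c\in\{0,-c_0\}$ and $p<n$. Then $\pi_a^*$ identifies $H^p(\Ome_a,c_0)$ with the $p$-th cohomology of the stalk of $\calA_c$ at $a$.

Suppose that $\alpha$ is a closed germ, and that $\xi\mapsto e^{c'\rho}\,i_\xi^*\alpha$ is continuous in $L^2$ for some $c'>c$. Then the class of $\alpha$ corresponds to the class of its restriction to $\Ome_a$.
\end{Lem}

\begin{proof}
Consider the complex of forms on $B_\eps\times\Ome_a$ which, after any cut-off in $\xi$, are limits of cylindrical forms in the graph norm of $d$ for the product measure $e^{2c'\rho(\sigma)}d\xi\,d\nu_a$. By \eqref{E:tube} and \eqref{E:loss}, passing between this norm and the norm of $\calC_{c'}(P)$ lowers $c'$ by at most $C\eps$. So the stalk is the direct limit of these complexes as $\eps\downarrow0$ and $c'\downarrow c$.

Let the operators $K$ and $\Pi$ for the weight $c'$ act on the second factor, with the usual sign rule. The identity $dK+Kd=1-\Pi$ holds on the dense subspace spanned by products of forms on the two factors. Hence it holds on all forms of degree less than $n$. The range of $\Pi$ is the locally square-integrable de Rham complex of $B_\eps$ with coefficients in $\calH^\bullet_{c'}$. By the Poincar\'e lemma its cohomology is $\calH^\bullet_{c'}$. The first assertion now follows from Theorem~\ref{T:indep}.

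The class of a closed germ $\alpha$ is the almost everywhere constant value of $\Pi\,i_\xi^*\alpha$. Under the continuity assumption this is the value at $\xi=0$.
\end{proof}

\begin{Lem}\label{L:global}
The cohomology of $\calA_0(G)$ is $\RR$ in degree $0$, and vanishes in degrees $0<p<n$.
\end{Lem}

\begin{proof}
By Lemma~\ref{L:stalk}, the inclusion $\calA_0\to\calA_{-c_0}$ induces isomorphisms of the cohomology sheaves in degrees less than $n$. The sheaves are fine, so the same is true for the cohomology of the global sections. By \eqref{E:sandwich}, these isomorphisms factor through the $L^2$-cohomology of $P$, which is $\RR$.
\end{proof}

\begin{Lem}\label{L:constant}
For $p<n$ the $p$-th cohomology sheaf of $\calA_0$ is locally constant.
\end{Lem}

\begin{proof}
Let $\delta=c_0/4$, and let $a'=ae^{\zeta}$ with $\zeta$ small. Identify $\Ome_a$ with $\Ome_{a'}$ by $i_\zeta$. By \eqref{E:quasi} and \eqref{E:loss},
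\[
 \calC_{4\delta}(\Ome_a)\subset\calC_{3\delta}(\Ome_{a'})\subset
 \calC_{2\delta}(\Ome_a)\subset\calC_{\delta}(\Ome_{a'}).
\]
By Theorem~\ref{T:indep}, the composition of any two consecutive inclusions induces an isomorphism in degree $p$. Hence so does each of the three inclusions.

If $\ome\in\calC_{c_0}(\Ome_a)$ is closed, then $\pi_a^*\ome$ is a closed section of $\calA_0$ on a fixed neighborhood of $a$. This defines a map from the constant sheaf $H^p(\Ome_a,c_0)$ to the cohomology sheaf.

In the chart $\Psi_{a'}$ the section $\pi_a^*\ome$ satisfies the continuity assumption of Lemma~\ref{L:stalk} with $c'=\delta$. Indeed, the continuity is clear for cylindrical forms, and by \eqref{E:loss} the operators $i_\xi^*\pi_a^*$ are uniformly bounded from the weight $c_0$ to the weight $\delta$. So on the stalks at $a'$ our map is induced by the first inclusion above. It is therefore an isomorphism.
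\end{proof}

\subsection{Proof of Theorem~\ref{T:hodge}}
Let $\calK$ be the sheaf of smooth forms on $G$ with coefficients in $\RR[Y_1,\dots,Y_r]$, where $\deg Y_i=2m_i$ and $dY_i=\eta_i$. By \eqref{E:y}, the map $\ev^*$ and the substitution $Y_i\mapsto y_i$ define a morphism of complexes $\Phi:\calK\to\calA_0$.

Locally $\eta_i=dz_i$. So the cohomology sheaves of $\calK$ are locally constant, with stalk $\RR[Y_1-z_1,\dots,Y_r-z_r]$. By Lemma~\ref{L:stalk}, the map induced by $\Phi$ on the stalks at $a$ is the map of the theorem.

Since $H^\bullet(G;\RR)=\Lambda[\eta_1,\dots,\eta_r]$, the complex $\calK(G)$ has the cohomology of a Koszul complex, namely $\RR$. Let $\mathcal Z$ be the cone of $\Phi$. It is a complex of fine sheaves which is bounded below. In degrees less than $n-1$ its cohomology sheaves are locally constant by Lemma~\ref{L:constant}, and the cohomology of $\mathcal Z(G)$ vanishes by Lemma~\ref{L:global}.

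Suppose that one of these sheaves is non-zero, and let $p$ be the lowest degree in which this happens. Then $H^p(\mathcal Z(G))$ is the space of global sections of that sheaf. This space is non-zero because $G$ is simply connected, which is a contradiction. So $\Phi$ induces isomorphisms on the cohomology of the stalks in degrees less than $n-1$. Since $n$ is arbitrary, the theorem follows. \hfill$\square$

\appendix
\section{The Weitzenb\"ock estimate}\label{S:weitz}

In this appendix we prove Lemma~\ref{L:weitz}.

\subsection{The curvature}
For $h,k\in H_0$ the normal component of $A_hk$ is
\[
 \II(h,k)=\int_0^1[h,\dot k]\,ds\ \in\ \g .
\]
This tensor has a bounded kernel in $\dot h,\dot k$, so it is Hilbert--Schmidt. Since $[A_h,A_k]=A_{[h,k]}$, the curvature $R(h,k)=[\Gamma_h,\Gamma_k]-\Gamma_{[h,k]}$ of $\Ome_a$ is given by the Gauss equation
\[
 \la R(h,k)u,v\ra=\la\II(k,u),\II(h,v)\ra-\la\II(h,u),\II(k,v)\ra .
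\]
Hence the operators $R_{ij}=R(e_i,e_j)$ satisfy $\sum_{i,j}\|R_{ij}\|^2<\infty$ on each $\Lambda^pH_0$.

Define $L_k:H_0\to H_0$ by $L_kh=\Gamma_hk$. By \eqref{E:Gamma} its Hilbert--Schmidt norm is at most $C|k|$. So the matrix $t_{ij}=\tr(L_{e_i}L_{e_j})$ defines a bounded operator on $\ell^2$.

\subsection{Proof of Lemma~\ref{L:weitz}}
Let $\iota_i$ be the contraction with $e_i$, and let $\ome_i=\iota_i\ome$. Only finitely many $\ome_i$ are non-zero, and $\sum|\ome_i|^2=p|\ome|^2$. By \eqref{E:ibp}, $\n_h^*=\beta(h)-\n_h$ and $d^*\ome=\sum\n_i^*\ome_i$. From \eqref{E:Xbeta} we get
\[
 [\n_j,\n_i^*]=\delta_{ij}+\la\mu,\II(e_j,e_i)\ra-R_{ji}+\n^*_{\Gamma_je_i}+\n_{\Gamma_ie_j}.
\]
Denote the sum of the first three terms by $V_{ij}$. Then
\[
 \|d^*\ome\|^2=\sum_{i,j}\Big((\n_j\ome_i,\n_i\ome_j)+2(\ome_i,\n_{\Gamma_je_i}\ome_j)+(V_{ij}\ome_i,\ome_j)\Big).
\]

On the other hand, $\iota_i\n_j\ome=\n_j\ome_i+\sum_l\la\Gamma_je_l,e_i\ra\,\ome_l$. Hence
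\begin{align*}
 \|\n\ome\|^2-\|d\ome\|^2&=\sum_{i,j}(\iota_i\n_j\ome,\iota_j\n_i\ome)\\
 &=\sum_{i,j}\Big((\n_j\ome_i,\n_i\ome_j)+2(\ome_i,\n_{\Gamma_je_i}\ome_j)+t_{ij}(\ome_i,\ome_j)\Big),
\end{align*}
where all the series converge absolutely by \eqref{E:Gamma}. Subtracting, we obtain
\[
 \|d\ome\|^2+\|d^*\ome\|^2-\|\n\ome\|^2=\sum_{i,j}\big((V_{ij}-t_{ij})\ome_i,\ome_j\big).
\]
At each point the matrix $(V_{ij}-t_{ij})$ has operator norm at most $C(1+|\mu|)$. The lemma follows. \hfill$\square$

\begin{thebibliography}{GRW}

\bibitem[Ai]{Ai} S.~Aida, \emph{Vanishing of one-dimensional $L^2$-cohomologies of loop groups}, J. Funct. Anal. \textbf{261} (2011), 2164--2213.

\bibitem[AP]{AP} M.~F. Atiyah and A.~N. Pressley, \emph{Convexity and loop groups}, Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983, 33--63.

\bibitem[Br]{Br} M.~Braverman, \emph{Background cohomology of a non-compact K\"ahler $G$-manifold}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2235--2262.

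\bibitem[CLW]{CLW} X.~Chen, X.-M. Li and B.~Wu, \emph{A Poincar\'e inequality on loop spaces}, J. Funct. Anal. \textbf{259} (2010), 1421--1442.

\bibitem[CT]{CT} J.-M. Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem[DL]{DL} B.~K. Driver and T.~Lohrenz, \emph{Logarithmic Sobolev inequalities for pinned loop groups}, J. Funct. Anal. \textbf{140} (1996), 381--448.

\bibitem[Eb]{Eb} A.~Eberle, \emph{Absence of spectral gaps on a class of loop spaces}, J. Math. Pures Appl. \textbf{81} (2002), 915--955.

\bibitem[EL]{EL} K.~D. Elworthy and X.-M. Li, \emph{Geometric stochastic analysis on path spaces}, Proc. ICM Madrid, vol.~III, Eur. Math. Soc., 2006, 575--594.

\bibitem[FF1]{FF1} S.~Fang and J.~Franchi, \emph{De Rham--Hodge--Kodaira operator on loop groups}, J. Funct. Anal. \textbf{148} (1997), 391--407.

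\bibitem[FF2]{FF2} S.~Fang and J.~Franchi, \emph{A differentiable isomorphism between Wiener space and path group}, S\'eminaire de Probabilit\'es XXXI, Lecture Notes in Math. 1655, Springer, 1997, 54--61.

\bibitem[Ge]{Ge} E.~Getzler, \emph{Dirichlet forms on loop space}, Bull. Sci. Math. \textbf{113} (1989), 151--174.

\bibitem[GRW]{GRW} F.~Gong, M.~R\"ockner and L.~Wu, \emph{Poincar\'e inequality for weighted first order Sobolev spaces on loop spaces}, J. Funct. Anal. \textbf{185} (2001), 527--563.

\bibitem[Gr1]{Gr75} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem[Gr2]{Gr91} L.~Gross, \emph{Logarithmic Sobolev inequalities on loop groups}, J. Funct. Anal. \textbf{102} (1991), 268--313.

\bibitem[Gr3]{Gr93} L.~Gross, \emph{Uniqueness of ground states for Schr\"odinger operators over loop groups}, J. Funct. Anal. \textbf{112} (1993), 373--441.

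\bibitem[JL]{JL} J.~D.~S. Jones and R.~L\'eandre, \emph{$L^p$-Chen forms on loop spaces}, Stochastic Analysis (Durham, 1990), Cambridge Univ. Press, 1991, 103--162.

\bibitem[Ku]{Ku} S.~Kusuoka, \emph{de Rham cohomology of Wiener--Riemannian manifolds}, Proc. ICM Kyoto 1990, Math. Soc. Japan, 1991, 1075--1082.

\bibitem[MM]{MM} M.-P. Malliavin and P.~Malliavin, \emph{Integration on loop groups. I. Quasi invariant measures}, J. Funct. Anal. \textbf{93} (1990), 207--237.

\bibitem[Mu]{Mu} F.~Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{5} (1978), 489--507.

\bibitem[PS]{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford Univ. Press, 1986.

\bibitem[Sh1]{Sh86} I.~Shigekawa, \emph{de Rham--Hodge--Kodaira's decomposition on an abstract Wiener space}, J. Math. Kyoto Univ. \textbf{26} (1986), 191--202.

\bibitem[Sh2]{Sh97} I.~Shigekawa, \emph{Differential calculus on a based loop group}, New Trends in Stochastic Analysis, World Scientific, 1997, 375--398.

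\end{thebibliography}

\end{document}
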